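\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\PP{\mathbb P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Def}{Definition}
\newtheorem{Lem}{Lemma}

\title{Navier--Stokes equations without vertical viscosity:\\
global null controllability from any open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the incompressible Navier--Stokes equations on $\T^3$ with
viscosity in the two horizontal directions only. We prove that every
divergence-free initial velocity in $H^5$ can be brought exactly to rest, in
any positive time, by a force supported in any given nonempty open set. The
linearization at rest is not null controllable when this set misses a
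horizontal slab. The proof makes the flow exactly irrotational in one thin
horizontal layer, and then expands that layer. Its main analytic ingredient
is an observability inequality for Kolmogorov type systems whose
coefficients depend on all the variables.
\end{abstract}

\section{Introduction}

We are interested in the anisotropic Navier--Stokes system
\begin{equation}\label{NS}
\left\{\begin{array}{ll}
\partial_tu+u\cdot\nabla u-\Delta_hu+\nabla p=F&\text{in }(0,T)\times\T^3,\\
\dv u=0&\text{in }(0,T)\times\T^3,\\
u(0)=u_0,
\end{array}\right.
\end{equation}
where $\T=\R/2\pi\Z$, $x=(x_h,x_3)\in\T^2\times\T$,
$\nabla_h=(\partial_1,\partial_2)$ and $\Delta_h=\partial_1^2+\partial_2^2$.
The force $F$ is the control. We write $\|\cdot\|$ for the norm of $L^2(\T^3)$
and $\|\cdot\|_n$ for that of $H^n(\T^3)$. Our first result concerns
\eqref{NS}. The second is the linear estimate on which it rests.

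\subsection{Null controllability}

\begin{Def}[Global null controllability]
Let $T>0$, let $\omega\subset\T^3$ be open and let $k\geqslant5$ be an integer.
We call \eqref{NS} \emph{globally null controllable in $H^k$, from $\omega$,
in time $T$} when the following holds. For each divergence-free $u_0\in H^k$
there is a force $F\in L^2(0,T;H^{k-1})$, vanishing outside $\omega$, for
which \eqref{NS} has a solution $u\in C([0,T];H^{k-1})$ with $u(T)=0$.
\end{Def}

Solutions with this regularity are unique.

\begin{thm}\label{Thm:NS}
For every nonempty open set $\omega\subset\T^3$, every $T>0$ and every integer
$k\geqslant5$, system \eqref{NS} is globally null controllable in $H^k$, from
$\omega$, in time $T$.
\end{thm}

The nonlinearity is essential, even for small data. For the system linearized
at rest, the vorticity solves the free two-dimensional heat equation on every
horizontal plane that misses $\overline\omega$, so the control has no effect
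on it there.

Nor does it suffice to carry each fluid particle through $\omega$, as one does
for the Euler equations. Horizontal diffusion instantly spreads vorticity back
into the fluid that has just left $\omega$.

\subsection{Observability of Kolmogorov type systems}

Let $\omega_0\Subset\omega_h$ be two open discs of $\T^2$, let
$\chi\in C_c^\infty(\omega_h)$ be equal to $1$ on $\omega_0$, and let $c_0>0$.
Consider the system
\begin{equation}\label{Kol}
\partial_ty+U\cdot\nabla y+By-\Delta_hy=0\quad\text{in }(0,T)\times\T^3,
\end{equation}
where $y$ takes values in $\R^3$, $U\in C^1([0,T];C^\infty(\T^3;\R^3))$ and
$B\in C([0,T];C^\infty(\T^3;\R^{3\times3}))$. A hat denotes Fourier
coefficients in $x$.

\begin{Def}[The class $\mathcal C(R)$]
Let $R\geqslant2$ and set $G:=\nabla_hU_3$. We write $(U,B)\in\mathcal C(R)$
if, at every time,
\begin{equation}\label{C1}
\sum_{q\in\Z^3}e^{(|q_3|/R)^{2/3}}\Big(\langle q\rangle^3|\widehat U(q)|
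+\langle q\rangle|\partial_t\widehat U(q)|+|\widehat B(q)|\Big)\leqslant R,
\end{equation}
\begin{equation}\label{C2}
|G|\geqslant c_0\ \text{ for }x_h\notin\omega_0,\qquad
|G|+|\nabla_hG|\geqslant c_0\ \text{ everywhere}.
\end{equation}
\end{Def}

These classes increase with $R$. Condition \eqref{C1} is a Gevrey bound in
$x_3$. Condition \eqref{C2} says that, on each horizontal plane, the critical
points of $U_3$ lie in $\omega_0$ and have nonzero Hessian.

\begin{thm}\label{Thm:Obs}
For each integer $k\geqslant0$ there is $m=m(\omega_0,\chi,c_0,k)$ with the
following property. If $R\geqslant2$, $T\geqslant1/R$ and
$(U,B)\in\mathcal C(R)$, then all solutions of \eqref{Kol} with $y(0)\in L^2$
satisfy
$$\|y(T)\|\leqslant e^{R^m}\,\|\chi y\|_{L^2(0,T;H^{-k})}.$$
\end{thm}

\subsection{Motivations and earlier work}

\subsubsection{Motivations}

System \eqref{NS} comes from geophysical fluid dynamics, where the vertical
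eddy viscosity is much smaller than the horizontal one. Its Cauchy theory was
developed by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG}, Iftimie
\cite{If} and Paicu \cite{Pa}. It lies between the Euler and the Navier--Stokes
equations, so it is natural to ask for it J.-L.~Lions' question of global
controllability \cite{Li}.

\subsubsection{Controllability of incompressible fluids}

Exact controllability of the Euler equations was proved by Coron \cite{C1} in
dimension two and by Glass \cite{Gl} in dimension three, using the return
method. With full viscosity, small-time global null controllability is due to
Coron and Fursikov \cite{CF} on closed surfaces, to Fursikov and Imanuvilov
\cite{FI99} on tori, and to Coron, Marbach and Sueur \cite{CMS} under Navier
boundary conditions.

These viscous proofs end with a local result, deduced from the null
controllability of a linearized parabolic system. That step is unavailable for
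\eqref{NS}. To our knowledge, null controllability of \eqref{NS} from a small
ball was open, even for small data and large time.

We borrow several ideas from this literature. Section \ref{Sec:global} is
Coron's return method with the time scaling of \cite{C2}. Glass and Horsin
\cite{GH} used harmonic approximation to move interfaces. The unknown $w$ of
Section \ref{Sec:wp} is the classical impulse variable, see \cite{Os}.
Controlling a nonlinear equation on a sequence of shrinking time intervals is
done in \cite{LTT} and, in a form closer to ours, in \cite{ACU}.

\subsubsection{Observability}

The model $\partial_t+x^\gamma\partial_z-\partial_x^2$, observed on strips, was
studied by Beauchard \cite{Be}. A critical point of the velocity away from the
observed strip creates a positive minimal time if $\gamma=2$, and destroys
observability if $\gamma\geqslant3$ \cite{Be,BHHR,DR}. This explains the first
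condition in \eqref{C2}. Koenig \cite{Ko} found obstructions for regions that
miss an interval of values of $z$. For quadratic operators on the whole space,
see \cite{BPS}.

The comparison between the cost of a Carleman estimate and the dissipation of
Fourier modes is the technique of \cite{BCG,Be,BC}. In those papers the modes
decouple. In \eqref{Kol} they do not, and we use exponential weights in
frequency, in the spirit of Tataru \cite{Ta}. Proposition \ref{Prop:hypo} is
a version of the usual kinetic gain of regularity \cite{Bo}, proved with a
multiplier as in \cite{HPS}. The Carleman weight is of Fursikov--Imanuvilov
type \cite{FI96}. The final summation is Miller's form \cite{Mi} of the
Lebeau--Robbiano method \cite{LR}.

\subsection{Structure of the paper}

Section \ref{Sec:wp} rewrites \eqref{NS} with a drift as an additional control.

Section \ref{Sec:lin} contains three linear estimates, from which Theorem
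\ref{Thm:Obs} is deduced in Section \ref{Sec:obs}.

In Section \ref{Sec:layer}, we make a small solution irrotational in a thin
layer.

In Section \ref{Sec:local}, we expand this layer until every remaining
horizontal plane meets $\omega$, and we then reach zero.

Section \ref{Sec:global} removes the smallness assumption (Theorem
\ref{Thm:NS}).

Section \ref{Sec:ccl} lists open problems. Two auxiliary proofs are given in
the appendices.

\section{Well-posedness and vertical propagation}\label{Sec:wp}

After translating and shrinking $\omega$, we may assume that
$$\omega=\omega_h\times(-2\lambda,2\lambda),\qquad0<\lambda<1.$$
We fix a disc $\omega_0\Subset\omega_h$. Layers are denoted by
$\Sigma(\alpha,\beta):=\T^2\times(\alpha,\beta)$ and
$\Sigma(r):=\Sigma(-r,r)$. Outside Sections \ref{Sec:lin} and \ref{Sec:obs},
$k\geqslant5$ is fixed.

\subsection{An auxiliary system}

Let $\PP=\mathrm{Id}-\nabla\Delta^{-1}\dv$ be the Leray projector, which
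preserves constants. Set
$$L_Uw:=U\cdot\nabla w+\sum_{i=1}^3w_i\nabla U_i.$$
We have $L_U\nabla\Psi=\nabla(U\cdot\nabla\Psi)$ and
$L_uu=u\cdot\nabla u+\frac12\nabla|u|^2$. Hence
\begin{equation}\label{Lie}
\PP L_U\PP w=\PP L_Uw,\qquad\PP L_uu=\PP(u\cdot\nabla u).
\end{equation}
Define the vector space
$$\mathcal A:=\{\PP b+\beta\ :\ b,\beta\in C_c^\infty(\omega;\R^3)\}.$$
A \emph{drift} is a finite linear combination $a(t)=\PP b(t)+\beta(t)$ of
elements of $\mathcal A$, with coefficients smooth in $t$. It always comes with
its pair $(b,\beta)$, and we say that it vanishes when $b$ and $\beta$ do. We
shall control the system
\begin{equation}\label{V}
\partial_tv+\PP L_{a+v}v-\Delta_hv=\PP f,\qquad\dv v=0,
\end{equation}
where $a$ is a drift and $f$ vanishes outside $\omega$. By \eqref{Lie}, if $v$
solves \eqref{V}, then
\begin{equation}\label{back}
u:=v+\PP b,\qquad F:=f-L_\beta v+\partial_tb+L_ub-\Delta_hb
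\end{equation}
satisfy the first two equations of \eqref{NS}. Moreover $F$ vanishes outside
$\omega$, and $u=v$ whenever the drift vanishes.

To a solution $v$ of \eqref{V} we attach the linear equation, without pressure,
\begin{equation}\label{W}
\partial_tw+L_{a+v}w-\Delta_hw=f.
\end{equation}

\subsection{Well-posedness}

\begin{Prop}\label{Prop:wp}
Let $a$ be a drift on $[0,T]$, let $f\in L^2(0,T;H^k)$, and let $v(0)\in H^k$
be divergence free. The constants below depend only on $a$, $T$ and $k$.
\begin{itemize}
\item[(i)] System \eqref{V} has a unique maximal solution, continuous with
values in $H^k$. It exists as long as $\|v\|_3$ stays bounded, and
$$\tfrac d{dt}\|v\|_n\leqslant C(1+\|v\|_3)\|v\|_n+\|f\|_n,
\qquad3\leqslant n\leqslant k.$$
\item[(ii)] Two solutions $v,v'$, bounded by $1$ in $H^3$, with the same
initial value and with controls $f,f'$, satisfy
$\|v-v'\|_2\leqslant C\|f-f'\|_{L^2H^2}$.
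\item[(iii)] For $w(0)\in H^{k-1}$, equation \eqref{W} has a unique solution,
continuous with values in $H^{k-1}$, and
$$\tfrac d{dt}\|w\|_{k-1}\leqslant C(1+\|v\|_k)\|w\|_{k-1}+\|f\|_{k-1}.$$
If $\PP w(0)=v(0)$, then $\PP w=v$ at all times.
\end{itemize}
\end{Prop}

The operator $-\Delta_h$ is nonnegative and commutes with derivatives and with
$\PP$. So existence, uniqueness and the estimates follow from the classical
energy method for the Euler and transport equations \cite[Chapter~3]{MB}. For
the last assertion, \eqref{Lie} shows that $e=\PP w-v$ solves
$\partial_te+\PP L_{a+v}e-\Delta_he=0$, and the $L^2$ estimate gives $e=0$.

In particular, if $w(0)=v(0)$ and the right-hand side below is small, then the
solutions exist on $[0,T]$ and
\begin{equation}\label{small}
\sup_t\big(\|v\|_k+\|w\|_{k-1}\big)\leqslant C\big(\|v(0)\|_k+\|f\|_{L^2H^k}\big).
\end{equation}

\subsection{Vertical propagation}

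\begin{Lem}\label{Lem:prop}
Let $\gamma_\pm\in C^1([t_0,t_1])$ satisfy $0<\gamma_+-\gamma_-<2\pi$, and put
$\Sigma_t=\Sigma(\gamma_-(t),\gamma_+(t))$. Let $U\in C([t_0,t_1];C^1(\T^3))$
satisfy
\begin{equation}\label{out}
U_3\leqslant\gamma_-'(t)\ \text{ on }\{x_3=\gamma_-(t)\},\qquad
U_3\geqslant\gamma_+'(t)\ \text{ on }\{x_3=\gamma_+(t)\}.
\end{equation}
If $w\in C([t_0,t_1];H^2)$ solves $\partial_tw+L_Uw-\Delta_hw=g$ in $\Sigma_t$,
then
$$\|w(t_1)\|_{L^2(\Sigma_{t_1})}\leqslant e^{C(t_1-t_0)\|\nabla U\|_\infty}
\Big(\|w(t_0)\|_{L^2(\Sigma_{t_0})}+\int_{t_0}^{t_1}\|g\|_{L^2(\Sigma_t)}dt\Big).$$
\end{Lem}

\noindent\textbf{Proof of Lemma \ref{Lem:prop}:}
Differentiate $\int_{\Sigma_t}|w|^2$. The diffusion contributes
$-2\int_{\Sigma_t}|\nabla_hw|^2$, with no boundary term. The only boundary
terms are
$$\int_{x_3=\gamma_+}(\gamma_+'-U_3)|w|^2
+\int_{x_3=\gamma_-}(U_3-\gamma_-')|w|^2\leqslant0.$$
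Gronwall's lemma concludes. \hfill$\Box$

\medskip
Condition \eqref{out} holds in particular when both faces of the layer move
inwards at a speed at least $\|U\|_\infty$.

\subsection{Available drifts}

The next statement is proved in Appendix \ref{App:drift}.

\begin{Prop}\label{Prop:drift}
\begin{itemize}
\item[(i)] For every $x\in\T^3$, $\{a(x):a\in\mathcal A\}=\R^3$.
\item[(ii)] If $|c_-|<2\lambda$ and $0<c_+-c_-<2\pi$, then some
$a\in\mathcal A$ satisfies $a_3<-1$ on $\{x_3=c_-\}$ and $a_3>1$ on
$\{x_3=c_+\}$.
\item[(iii)] There are $a^0\in\mathcal A$, $\delta\in(0,\lambda/2)$ and $c_0>0$
such that $a^0$ is harmonic in $\Sigma(\lambda)$, and $G=\nabla_ha^0_3$
satisfies \eqref{C2} in $\Sigma(2\delta)$ with constant $2c_0$.
\end{itemize}
\end{Prop}

\section{Dissipation and Carleman estimates}\label{Sec:lin}

In this section $(U,B)\in\mathcal C(R)$ on $[0,\tau]$, where $\tau=1/R$. We set
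$$P:=\partial_t+U_3\partial_3-\Delta_h,\qquad D_3:=-i\partial_3,\qquad
\ell:=\langle D_3\rangle^{1/3}.$$
The frequencies dual to $(x_h,x_3)$ are $(\xi,\eta)$. All functions are $C^1$
in time and smooth in space.

Here and in Section \ref{Sec:obs}, constants $C$ depend only on
$\omega_0,\chi,c_0,k$. As $R\geqslant2$, they can be absorbed in factors $R^C$.
We use two large parameters,
\begin{equation}\label{sN}
s\geqslant R^{m_0},\qquad N:=s^{7/4}.
\end{equation}
The exponent $m_0$ is fixed so large that each of the finitely many factors
$R^C$ below is at most $s^{1/100}$. The choice of $N$ ensures both $N\ll s^2$
and $N^{2/3}\gg s$.

\subsection{Dissipation of vertical frequencies}

\begin{Prop}\label{Prop:hypo}
Every $v$ satisfies
$$\int_0^\tau\big(\|\nabla_hv\|^2+\|G\,\ell v\|^2+\|\ell^{1/2}v\|^2\big)dt
\leqslant R^C\Big(\|v(0)\|^2+\int_0^\tau\|v\|\,\|Pv\|\,dt\Big).$$
\end{Prop}

\noindent\textbf{Proof of Proposition \ref{Prop:hypo}:}
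Let $E$ be the quantity in parentheses on the right, and put
$\|v\|_*^2=\|v\|^2+\|\nabla_hv\|^2$. Since $|\partial_3U_3|\leqslant1/\tau$,
the energy estimate gives
\begin{equation}\label{energy}
\sup_t\|v\|^2+\int_0^\tau\|v\|_*^2\,dt\leqslant CE.
\end{equation}
Let $W$ be a product of two spatial derivatives of $U_3$ of order at most two,
and let $\alpha\in\{\frac12,1\}$. We have
$\langle\eta\rangle^{\alpha/3}
|\langle\eta\rangle^{\alpha/3}-\langle\eta'\rangle^{\alpha/3}|
\leqslant|\eta-\eta'|$. So \eqref{C1} and Schur's test give
\begin{equation}\label{comm}
\|\ell^\alpha[\ell^\alpha,W]\|_{L^2\to L^2}\leqslant R^C.
\end{equation}

\noindent\emph{Step 1: a commutator.} For $j=1,2$, let $\sigma_j$ be the
Fourier multiplier with symbol
$$\sigma_j(\xi,\eta)=\frac{\xi_j\,\eta\,\langle\eta\rangle^{-2/3}}
{|\xi|^2+\langle\eta\rangle^{2/3}}.$$
A direct computation shows that
$$|\sigma_j|\leqslant1,\qquad
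|\partial_\eta\sigma_j|\leqslant\frac C{\langle\eta\rangle},\qquad
\eta\,\partial_{\xi_i}\sigma_j=\delta_{ij}\langle\eta\rangle^{2/3}
+O(\langle\xi\rangle^2).$$
Write $q=(\xi,\eta)-(\xi',\eta')$. The first two bounds give
$|\eta'|\,|\sigma_j(\xi,\eta)-\sigma_j(\xi,\eta')|\leqslant C|q_3|$, as one sees
by separating the cases $|q_3|\leqslant|\eta'|/2$ and $|q_3|>|\eta'|/2$. Also,
$\langle\xi\rangle^2+\langle\xi'\rangle^2\leqslant
C\langle q\rangle\langle\xi\rangle\langle\xi'\rangle$. Hence the matrix of
$[\sigma_j,U_3\partial_3]$ in the Fourier basis is
$$i\widehat U_3(q)\,\eta'\big(\sigma_j(\xi,\eta)-\sigma_j(\xi',\eta')\big)
=\widehat G_j(q)\langle\eta'\rangle^{2/3}
+O\big(|\widehat U_3(q)|\langle q\rangle^2\langle\xi\rangle\langle\xi'\rangle\big).$$
By Schur's test,
\begin{equation}\label{key}
[\sigma_j,U_3\partial_3]=G_j\ell^2+\mathcal E_j,\qquad
|\langle\mathcal E_jv,v'\rangle|\leqslant CR\|v\|_*\|v'\|_*.
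\end{equation}

\noindent\emph{Step 2: estimate of $G\ell v$.} Differentiate
$Q:=\sum_j\re\langle G_j\sigma_jv,v\rangle$, using
$\partial_tv=Pv+\Delta_hv-U_3\partial_3v$. The terms containing $\partial_tG$,
$Pv$ or $\Delta_hv$ are bounded by $R^C(\|v\|_*^2+\|v\|\|Pv\|)$. After an
integration by parts in $x_3$, the others are
$$\sum_j\re\Big(\langle\partial_3(U_3G_j)\,\sigma_jv,v\rangle
-\langle G_j[\sigma_j,U_3\partial_3]v,v\rangle\Big).$$
By \eqref{key} and \eqref{comm}, we obtain
$$Q'+\|G\ell v\|^2\leqslant R^C\big(\|v\|_*^2+\|v\|\|Pv\|\big).$$
Since $|Q|\leqslant CR\|v\|^2$, \eqref{energy} yields
$\int_0^\tau\|G\ell v\|^2\leqslant R^CE$.

\smallskip
\noindent\emph{Step 3: estimate of $\ell^{1/2}v$.} Let $H=\partial_iG_j$ with
$i,j\in\{1,2\}$. From $H\ell v=\partial_i(G_j\ell v)-G_j\ell\partial_iv$ we get
$$\langle H^2\ell v,v\rangle=-\langle G_j\ell v,\partial_i(Hv)\rangle
-\langle\partial_iv,\ell(HG_jv)\rangle.$$
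By \eqref{comm}, this is bounded by $R^C(\|G\ell v\|^2+\|v\|_*^2)$. So is
$\langle|G|^2\ell v,v\rangle$. We add these bounds, then use \eqref{comm} with
$\alpha=\frac12$ and the inequality $|G|^2+|\nabla_hG|^2\geqslant c_0^2/2$.
This gives $\|\ell^{1/2}v\|^2\leqslant R^C(\|G\ell v\|^2+\|v\|_*^2)$, and
Step~2 concludes. \hfill$\Box$

\medskip
For a solution $y$ of \eqref{Kol} we have $Py=-U_h\cdot\nabla_hy-By$. The
energy estimate and Proposition \ref{Prop:hypo} therefore give
\begin{equation}\label{ybound}
\sup_t\|y\|^2+\int_0^\tau\|\nabla_hy\|^2\leqslant C\|y(0)\|^2,\qquad
\int_0^\tau\|y\|_{1/6}^2\leqslant R^C\|y(0)\|^2.
\end{equation}

\subsection{Carleman estimate}

The following inequality is proved in Appendix \ref{App:Carl}. Norms with the
subscript $L^2$ alone are taken over $(0,\tau)\times\T^3$, and
$\mathcal T:=(0,\tau)\times\omega_0\times\T$.

\begin{Prop}\label{Prop:Carl}
There is a positive function $\varphi\in C^\infty(\T^2)$, depending only on
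$\omega_0$, with the following property. Fix $\theta\in C^\infty([0,1])$ and
put $\Phi=s(\varphi(x_h)+\theta(Rt))$. Assume \eqref{sN} with $m_0$ large
enough. If $v$ vanishes near $t=0$ and $t=\tau$, and its vertical frequencies
satisfy $|\eta|\leqslant3N$, then $z=e^\Phi v$ satisfies
$$s^3\|z\|_{L^2}^2+s\|\nabla_hz\|_{L^2}^2\leqslant
C\|e^\Phi Pv\|_{L^2}^2+Cs^3\|z\|_{L^2(\mathcal T)}^2.$$
\end{Prop}

From now on, $K:=10+\max\varphi$. We fix $\theta\leqslant0$, with $\theta=0$
on $[\frac25,\frac35]$ and $\theta=-K$ outside $(\frac15,\frac45)$.

\subsection{Exponential weights in frequency}

\begin{Lem}\label{Lem:conj}
Let $\rho(t,\eta)$ be real, even in $\eta$, $C^1$ in $t$, and independent of
$\eta$ for $|\eta|\geqslant3N$. Assume that $|\rho|\leqslant Ks$, that
$|\partial_t\rho|\leqslant KRs$, and that $\rho$ is $Ks/N$-Lipschitz in $\eta$.
Write $e^\rho$ for $e^{\rho(t,D_3)}$. Then there is a linear operator
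$\mathcal R$ such that $Pe^\rho y=\mathcal Re^\rho y$ for all solutions of
\eqref{Kol}, and such that, for every $v$ and every $(t,x_h)$,
$$\|\mathcal Rv\|_{L^2_{x_3}}\leqslant
R^C\big(s\|v\|_{L^2_{x_3}}+\|\nabla_hv\|_{L^2_{x_3}}\big).$$
\end{Lem}

\noindent\textbf{Proof of Lemma \ref{Lem:conj}:} The operator is
$$\mathcal R=\partial_t\rho-\big(e^\rho U_3e^{-\rho}-U_3\big)\partial_3
-e^\rho U_he^{-\rho}\cdot\nabla_h-e^\rho Be^{-\rho}.$$
Put $q_3=\eta-\eta'$ and $\mu=\rho(t,\eta)-\rho(t,\eta')$. By \eqref{sN},
$$|\mu|\leqslant Ks\min\{2,|q_3|/N\}\leqslant2Ks^{-1/6}|q_3|^{2/3}
\leqslant(|q_3|/R)^{2/3}.$$
Moreover $|\eta'\mu|\leqslant6Ks|q_3|$. For $|\eta'|\leqslant6N$, this is the
Lipschitz bound. For $|\eta'|>6N$, either $\mu=0$, or $|\eta|<3N$ and then
$|\eta'|\leqslant2|q_3|$. Consequently,
$$e^\mu\leqslant e^{(|q_3|/R)^{2/3}},\qquad
|\eta'(e^\mu-1)|\leqslant6Ks|q_3|\,e^{(|q_3|/R)^{2/3}}.$$
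Schur's test in $\eta$, at fixed $(t,x_h)$, and \eqref{C1} give the result.
\hfill$\Box$

\section{Observability from a vertical tube}\label{Sec:obs}

We now establish Theorem \ref{Thm:Obs}. By density, it suffices to consider
smooth initial data.

\subsection{An inequality with exponentially small remainder}

\begin{Prop}\label{Prop:interp}
There is $K_2$, independent of $R$ and $s$, such that, in the setting of
Section \ref{Sec:lin}, the solutions of \eqref{Kol} satisfy
$$\|y(\tau)\|\leqslant e^{K_2s}\|\chi y\|_{L^2(0,\tau;H^{-k})}+e^{-s}\|y(0)\|
\qquad\text{for all }s\geqslant R^{m_0}.$$
\end{Prop}

\noindent\textbf{Proof of Proposition \ref{Prop:interp}:}
Assume $\|y(0)\|=1$. Put $\mathcal O=\|y\|_{L^2(\mathcal T)}$ and
$I=(\frac25\tau,\frac35\tau)$, and let $\Pi$ be the projection onto the
frequencies $|\eta|\leqslant2N$. Let $\varrho$ be the continuous function equal
to $0$ on $(-\infty,1]$, equal to $1$ on $[2,\infty)$, and affine in between.

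\smallskip
\noindent\emph{Step 1: high frequencies.} Take
$\rho=10\,sRt\,\varrho(|\eta|/N)$ and $v=e^\rho y$, so that $\|v(0)\|=1$. We
combine Proposition \ref{Prop:hypo} with Lemma \ref{Lem:conj} and absorb the
term containing $\nabla_hv$. This gives
$$\|G\ell v\|_{L^2}^2\leqslant R^C\big(1+s\|v\|_{L^2}^2\big).$$
For $x_h\in\omega_0$ we use $\rho\leqslant10s$. For $x_h\notin\omega_0$ we use
$|G|\geqslant c_0$, and the fact that $\rho=0$ when $|\eta|\leqslant N$. Thus
$$\|v\|_{L^2}^2\leqslant e^{20s}\mathcal O^2+\|y\|_{L^2}^2
+c_0^{-2}N^{-2/3}\|G\ell v\|_{L^2}^2.$$
Since $sN^{-2/3}=s^{-1/6}$, these two inequalities imply
$\|v\|_{L^2}^2\leqslant2e^{20s}\mathcal O^2+C$. Now $\rho\geqslant4s$ for
$t\in I$ and $|\eta|\geqslant2N$. Therefore
\begin{equation}\label{high}
\|(1-\Pi)y\|_{L^2(I\times\T^3)}\leqslant2e^{6s}\mathcal O+Ce^{-4s}.
\end{equation}

\noindent\emph{Step 2: low frequencies.} This time, take
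$\rho=-Ks\,\varrho(|\eta|/N-1)$ and $v=(e^\rho-e^{-Ks})y$. The multiplier
$e^\rho-e^{-Ks}$ lies in $[0,1]$, vanishes for $|\eta|\geqslant3N$, and is at
least $\frac12$ for $|\eta|\leqslant2N$. By Lemma \ref{Lem:conj},
$$Pv=\mathcal Rv+e^{-Ks}(\mathcal Ry-Py).$$
Choose $\zeta\in C_c^\infty(0,\tau)$ with $0\leqslant\zeta\leqslant1$,
$|\zeta'|\leqslant CR$, and $\zeta=1$ on $[\frac15\tau,\frac45\tau]$. Put
$z=e^\Phi\zeta v$. We have $e^{\Phi-Ks}\leqslant e^{-10s}$ everywhere, and
$e^\Phi\leqslant e^{-10s}$ on the support of $\zeta'$. The weight $\Phi$ does
not depend on $x_3$, so Lemma \ref{Lem:conj} and \eqref{ybound} give
$$\|e^\Phi P(\zeta v)\|_{L^2}\leqslant
R^C\big(s\|z\|_{L^2}+\|\nabla_hz\|_{L^2}+se^{-10s}\big).$$
Apply Proposition \ref{Prop:Carl} to $\zeta v$. The first two terms are
absorbed by its left-hand side. Since $e^\Phi\zeta\geqslant1$ on $I$, we obtain
\begin{equation}\label{low}
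\|\Pi y\|_{L^2(I\times\T^3)}\leqslant2\|z\|_{L^2}
\leqslant Ce^{Ks}\mathcal O+e^{-4s}.
\end{equation}

\noindent\emph{Step 3: conclusion.} We have $\|y(\tau)\|\leqslant C\|y(t)\|$
for $t\in I$. Hence \eqref{high} and \eqref{low} give, with $K_1=K+1$,
$$\|y(\tau)\|\leqslant e^{K_1s}\mathcal O+e^{-2s}.$$
Splitting frequencies at a level $M\geqslant1$ and using \eqref{ybound}, we
also have
$$\mathcal O\leqslant\|\chi y\|_{L^2}\leqslant
M^k\|\chi y\|_{L^2H^{-k}}+R^CM^{-1/6}.$$
It remains to choose $M=e^{6(K_1+3)s}$. \hfill$\Box$

\subsection{Proof of Theorem \ref{Thm:Obs}}

By restricting to $[T-1/R,T]$, we may assume $T=1/R$. For $n\geqslant1$, set
$$t_n=\frac1{nR},\qquad R_n=n(n+1)R,\qquad s_n=R_n^{m_0}.$$
The interval $(t_{n+1},t_n)$ has length $1/R_n$, and $(U,B)\in\mathcal C(R_n)$.
Writing $X=\|\chi y\|_{L^2(0,T;H^{-k})}$, Proposition \ref{Prop:interp} gives
$$\|y(t_n)\|\leqslant e^{K_2s_n}X+e^{-s_n}\|y(t_{n+1})\|.$$
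Since $\|y(t)\|$ is bounded, iteration yields
$$\|y(T)\|\leqslant X\sum_{n\geqslant1}\exp\Big(K_2s_n-\sum_{i<n}s_i\Big).$$
The exponent is $R^{m_0}$ times a number which is independent of $R$ and is
asymptotic to $-n^{2m_0+1}/(2m_0+1)$. It is therefore at most $(C-n)R^{m_0}$.
So the sum is at most $e^{R^m}$ for a suitable $m$. \hfill$\Box$

\subsection{Smooth null controls}

\begin{Prop}\label{Prop:control}
Let $(U,B)\in\mathcal C(R)$ on $[0,1/R]$ and let $z_0\in L^2$. There is $g$,
supported in $\omega_h\times\T$, with
$\|g\|_{L^2H^k}\leqslant Ce^{(2R)^m}\|z_0\|$, such that the solution of
$$\partial_tz+U\cdot\nabla z+Bz-\Delta_hz=g,\qquad z(0)=z_0,$$
vanishes at time $1/R$.
\end{Prop}

\noindent\textbf{Proof of Proposition \ref{Prop:control}:}
After time reversal, the adjoint equation is \eqref{Kol} with coefficients
$(-U,B^T-(\dv U)\mathrm{Id})\in\mathcal C(2R)$. Let $y$ range over the
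solutions of the backward adjoint equation. By Theorem \ref{Thm:Obs}, the
linear form $\chi y\mapsto-\langle z_0,y(0)\rangle$ is well defined, and its
norm in $L^2H^{-k}$ is at most $e^{(2R)^m}\|z_0\|$. It is represented by some
$\widetilde g\in L^2H^k$, and $g=\chi\widetilde g$ is the required control.
\hfill$\Box$

\section{Creation of an irrotational layer}\label{Sec:layer}

Let $a^0$, $\delta$ and $c_0$ be given by Proposition \ref{Prop:drift}(iii).
The next statement is the central step in the proof of Theorem \ref{Thm:NS}.

\begin{Prop}\label{Prop:layer}
For each $T_1\in(0,1]$ there is $t_*\in(0,T_1]$ with the following property.
For every $\varepsilon'>0$ there is $\varepsilon>0$ such that, if $v(0)=w(0)$
is divergence free and $\|v(0)\|_k\leqslant\varepsilon$, then one can find $f$,
supported in $\omega$, with $\|f\|_{L^2(0,t_*;H^k)}\leqslant\varepsilon'$, for
which the solution of \eqref{V}, \eqref{W} with $a=a^0$ satisfies
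$$w(t_*)=0\quad\text{in }\Sigma(\delta).$$
\end{Prop}

The velocity $a^0+v$ has only Sobolev regularity, so Theorem \ref{Thm:Obs}
cannot be applied to it. However, in a layer where $w$ is very small, it is
very close to a harmonic field.

In this section and the next, $\Lambda_j$ denotes any quantity of the form
$\exp(Cj^C)$, with $C$ independent of $j$ and of the data. We use the following
elementary fact. Suppose that $\varepsilon_1\leqslant\varepsilon$ and that
$\varepsilon_{i+1}\leqslant\Lambda_i\varepsilon_i^{5/4}$ for $i<j$. If
$\varepsilon$ is small enough, independently of $j$, then
\begin{equation}\label{fast}
\varepsilon_i\leqslant\varepsilon^{(6/5)^{i-1}}\qquad\text{for }i\leqslant j.
\end{equation}
Indeed, for any $\alpha>0$, the sum
$\sum_i\Lambda_i\varepsilon^{\alpha(6/5)^{i-1}}$ tends to $0$ with
$\varepsilon$, and the case $\alpha=1/20$ closes the induction. For the same
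reason, \eqref{fast} makes every sum
$\sum_{i\leqslant j}\Lambda_i\varepsilon_i^\alpha$ arbitrarily small, uniformly
in $j$.

\medskip
\noindent\textbf{Proof of Proposition \ref{Prop:layer}:}
By \eqref{small}, as long as $\varepsilon$ and $\|f\|_{L^2H^k}$ are below a
fixed threshold, the solutions exist on $[0,1]$ and satisfy
\begin{equation}\label{boot}
\|v\|_k+\|w\|_{k-1}+\|v\|_\infty\leqslant1,\qquad
|\nabla_hv_3|+|\nabla_h^2v_3|\leqslant c_0/2.
\end{equation}
For $j\geqslant1$ and $0\leqslant i\leqslant5$, put
$$\delta_j=\delta\Big(1+\frac1j\Big),\qquad
d_j=\frac{\delta_j-\delta_{j+1}}5,\qquad\Sigma_{j,i}=\Sigma(\delta_j-id_j).$$
Thus $\Sigma_{j,5}=\Sigma_{j+1,0}$. Define
$$R_j=Ad_j^{-n_0},\qquad t_1=0,\qquad t_{j+1}=t_j+1/R_j,\qquad t_*=\lim t_j.$$
The constants $A\geqslant2$ and $n_0\geqslant1$ are independent of the data,
and are large enough for Step 2 below. We also require
\begin{equation}\label{speed}
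t_*\leqslant T_1,\qquad(1+\|a^0\|_\infty)/R_j\leqslant d_j.
\end{equation}
Suppose that $f$ has been constructed on $(0,t_j)$, and set
$$\varepsilon_j:=\|w(t_j)\|_{L^2(\Sigma_{j,0})}.$$
We construct $f$ on $(t_j,t_{j+1})$ so that
\begin{equation}\label{goal}
\|f\|_{L^2(t_j,t_{j+1};H^k)}\leqslant\Lambda_j\varepsilon_j,\qquad
\varepsilon_{j+1}\leqslant\Lambda_j\varepsilon_j^{5/4}.
\end{equation}
By induction, \eqref{fast} is available. In particular, all the controls used
below stay under the threshold for \eqref{boot}.

\smallskip
\noindent\emph{Step 1: a harmonic approximation of the velocity.}
Let $(v^0,w^0)$ be the solution obtained by taking $f=0$ after $t_j$. By Lemma
\ref{Lem:prop} and \eqref{speed},
$\|w^0\|_{L^2(\Sigma_{j,1})}\leqslant C\varepsilon_j$ on $[t_j,t_{j+1}]$.

Let $\kappa(x_3)$ be a cutoff supported in $\Sigma_{j,1}$, equal to $1$ on
$\Sigma_{j,2}$, with $|\kappa^{(n)}|\leqslant C_nd_j^{-n}$. Then
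$\|\kappa w^0\|_4\leqslant Cd_j^{-4}$, and interpolation gives
\begin{equation}\label{kw}
\|\kappa w^0\|_r\leqslant\Lambda_j\varepsilon_j^{1-r/4},\qquad0\leqslant r\leqslant4.
\end{equation}
Define
$$U^\flat:=a^0+\PP\big((1-\kappa)w^0\big)=a^0+v^0-\PP(\kappa w^0).$$
Since $\Delta\PP=\Delta-\nabla\dv$ is local, $U^\flat$ and $\partial_tU^\flat$
are harmonic in $\Sigma_{j,2}$. By \eqref{W} and \eqref{boot}, they are
continuous in time with values in $L^2(\T^3)$, and bounded there by a fixed
constant. Interior estimates for harmonic functions give, for all multi-indices
$\alpha$,
\begin{equation}\label{harm}
|\partial^\alpha U^\flat|+|\partial^\alpha\partial_tU^\flat|
\leqslant(C/d_j)^{|\alpha|+2}\,|\alpha|!\qquad\text{in }\Sigma_{j,3}.
\end{equation}
Furthermore, \eqref{kw} with $r=15/4$ gives
$\|\PP(\kappa w^0)\|_{C^2}\leqslant\Lambda_j\varepsilon_j^{1/16}$, which is as
small as we wish. By \eqref{boot} and Proposition \ref{Prop:drift}(iii),
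$\nabla_hU_3^\flat$ therefore satisfies \eqref{C2} in $\Sigma_{j,3}$.

\smallskip
\noindent\emph{Step 2: extension to the torus.}
Multiplying $x_3$ by a Gevrey cutoff, we obtain a function $\Theta$ on $\T$
such that $|\Theta|<\delta_j-3d_j$, $\Theta(x_3)=x_3$ in $\Sigma_{j,4}$, and
$$|\Theta^{(n)}|\leqslant(C/d_j)^n\,n!^{3/2},\qquad n\geqslant1.$$
Let $B^\flat$ be the matrix such that
$L_{U^\flat}=U^\flat\cdot\nabla+B^\flat$, and set
$$(\widetilde U,\widetilde B)(t,x_h,x_3):=(U^\flat,B^\flat)(t,x_h,\Theta(x_3)).$$
Then \eqref{C2} holds on the whole torus. By \eqref{harm} and Fa\`a di Bruno's
formula, each $Z\in\{\widetilde U,\partial_t\widetilde U,\widetilde B\}$
satisfies
$$|\partial_{x_h}^\alpha\partial_3^nZ|\leqslant
Cd_j^{-9}(C/d_j^2)^n\,n!^{3/2},\qquad|\alpha|\leqslant6,\quad n\geqslant0.$$
Optimizing in $n$, we find, for some $c>0$,
$$|\widehat Z(q)|\leqslant Cd_j^{-9}\langle q_h\rangle^{-6}
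\exp\big(-c(d_j^2|q_3|)^{2/3}\big).$$
These constants do not depend on $A$ or $n_0$. Hence
$(\widetilde U,\widetilde B)\in\mathcal C(R_j)$ for $A$ and $n_0$ large enough.

\smallskip
\noindent\emph{Step 3: definition of the control.}
Proposition \ref{Prop:control} provides $g$ and $z$ such that
$\|g\|_{L^2H^k}\leqslant\Lambda_j\varepsilon_j$ and
$$\partial_tz+\widetilde U\cdot\nabla z+\widetilde Bz-\Delta_hz=g,\qquad
z(t_j)=\kappa w(t_j),\qquad z(t_{j+1})=0.$$
We take $f:=\kappa g$ on $(t_j,t_{j+1})$. It is supported in $\omega$ and
satisfies the first bound in \eqref{goal}. The function $z$ is continuous with
values in $H^4$. Its $H^1$ energy estimate, together with \eqref{kw} and
Proposition \ref{Prop:wp}(ii), gives
\begin{equation}\label{zb}
\|z\|_1\leqslant\Lambda_j\varepsilon_j^{3/4},\qquad
\|a^0+v-U^\flat\|_2\leqslant\|v-v^0\|_2+\|\kappa w^0\|_2
\leqslant\Lambda_j\varepsilon_j^{1/2}.
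\end{equation}

\noindent\emph{Step 4: the error.}
In $\Sigma_{j,4}$ we have $\kappa=1$ and
$(\widetilde U,\widetilde B)=(U^\flat,B^\flat)$. So, in this layer, $w-z$
vanishes at time $t_j$ and
$$\big(\partial_t+L_{a^0+v}-\Delta_h\big)(w-z)=-L_{a^0+v-U^\flat}\,z.$$
Sobolev embeddings give $\|L_Wz\|\leqslant C\|W\|_2\|z\|_1$. By \eqref{zb}, the
right-hand side has $L^2$ norm at most $\Lambda_j\varepsilon_j^{5/4}$. We apply
Lemma \ref{Lem:prop} to a layer shrinking from $\Sigma_{j,4}$ to
$\Sigma_{j,5}$, which \eqref{speed} allows. As $z(t_{j+1})=0$, this proves the
second bound in \eqref{goal}.

\smallskip
\noindent\emph{Step 5: conclusion.}
By \eqref{fast} and \eqref{goal},
$\|f\|_{L^2(0,t_*;H^k)}\leqslant\varepsilon'$ if $\varepsilon$ is small. The
corresponding solution is continuous on $[0,t_*]$. Finally,
$\|w(t_j)\|_{L^2(\Sigma(\delta))}\leqslant\varepsilon_j\to0$. \hfill$\Box$

\section{Null controllability for small data}\label{Sec:local}

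Note that $v=\PP w$ is a gradient in every layer where $w$ vanishes.

\subsection{Expansion of the layer}

\begin{Prop}\label{Prop:expand}
Let $T_1\in(0,1]$. There are $T_2\leqslant3T_1$ and a drift on $[0,T_2]$,
vanishing near both endpoints, with the following property. For every
$\varepsilon'>0$ there is $\varepsilon>0$ such that, if
$\|v(0)\|_k\leqslant\varepsilon$, then for some $f\in L^2(0,T_2;H^k)$ supported
in $\omega$, the solution of \eqref{V} satisfies
$\|v(T_2)\|_k\leqslant\varepsilon'$, and $v(T_2)$ is a gradient in
$\Sigma(\lambda,2\pi-\lambda)$.
\end{Prop}

\noindent\textbf{Proof of Proposition \ref{Prop:expand}:}
Let $t_*$ be as in Proposition \ref{Prop:layer}. Put $t'=T_1+t_*$ and
$T_2=t'+T_1$.

\smallskip
\noindent\emph{Step 1: construction of the drift.}
On $[0,T_1]$, the drift goes smoothly from $0$ to $a^0$. On $[T_1,t']$, it
equals $a^0$. On $[t',T_2]$, choose smooth functions $\gamma_\pm$ with
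$|\gamma_-|<2\lambda$, $0<\gamma_+-\gamma_-<2\pi$, and
$$\gamma_\pm(t')=\pm\delta,\qquad\mp\gamma_\pm'(t')>\|a^0\|_\infty,$$
$$\gamma_-(T_2)=\lambda,\qquad\gamma_+(T_2)=2\pi-\lambda,\qquad
\mp\gamma_\pm'(T_2)>0.$$
For each $t\in[t',T_2]$, some element of $\mathcal A$ satisfies \eqref{out}
strictly at time $t$, and hence at nearby times. Indeed, a large multiple of
the field of Proposition \ref{Prop:drift}(ii) does. At $t'$ we may take $a^0$,
and at $T_2$ we may take $0$. The inequalities are preserved by convex
combinations. A partition of unity in time therefore gives a drift which
satisfies \eqref{out} strictly on $[t',T_2]$, equals $a^0$ near $t'$, and
vanishes near $T_2$.

\smallskip
\noindent\emph{Step 2: the control.}
Set $w(T_1)=v(T_1)$. Use the control of Proposition \ref{Prop:layer} on
$(T_1,t')$, and $f=0$ elsewhere. The drift does not depend on the data, so
\eqref{small} shows that $\sup_t\|v\|_k$ is arbitrarily small when
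$\varepsilon$ is small. In particular, $a+v$ satisfies \eqref{out} on
$[t',T_2]$. Since $w(t')=0$ in $\Sigma(\delta)$, Lemma \ref{Lem:prop} gives
$w(T_2)=0$ in $\Sigma(\lambda,2\pi-\lambda)$. \hfill$\Box$

\subsection{Control of the remaining slab}

\begin{Prop}\label{Prop:slab}
Let $T_1\in(0,1]$. There is $\varepsilon>0$ with the following property. If
$\|v(0)\|_k\leqslant\varepsilon$ and $v(0)$ is a gradient in
$\Sigma(\lambda,2\pi-\lambda)$, then for some $f\in L^2(0,T_1;H^{k-1})$
supported in $\omega$, system \eqref{V} with $a=0$ has a solution
$v\in C([0,T_1];H^{k-1})$ with $v(T_1)=0$.
\end{Prop}

We rely on the following known result \cite{LR,FI96,Mi}. For $0<\tau\leqslant1$,
there is a linear map
$L^2(\T^2)\to L^2((0,\tau)\times\omega_0)$, of norm at most $e^{C/\tau}$, which
sends an initial value to a control driving the heat equation on $\T^2$ to zero
at time $\tau$.

\begin{Lem}\label{Lem:heat}
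The same holds with controls in $L^2(0,\tau;H^k(\T^2))$ supported in
$\omega_h$.
\end{Lem}

\noindent\textbf{Proof of Lemma \ref{Lem:heat}:}
Take a nonzero smooth function $\vartheta\geqslant0$ on $\T^2$, supported near
$0$, with nonnegative Fourier coefficients. Multiply it by the function whose
Fourier coefficients are $\langle\xi\rangle^{-k}$. The Fourier coefficients of
the product are comparable to $\langle\xi\rangle^{-k}$. Convolution with this
product is thus an isomorphism $L^2\to H^k$. It commutes with $\Delta_h$, and
it sends functions supported in $\overline{\omega_0}$ to functions supported in
$\omega_h$.

Conjugating the control map by this isomorphism, we obtain $H^k$ controls for
$H^k$ data. Free evolution during a time $\tau/2$ maps $L^2$ to $H^k$ with norm
at most $C\tau^{-k/2}$, and the lemma follows. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Proposition \ref{Prop:slab}:} Put
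$$t_j=T_1\Big(1-\frac1j\Big),\qquad r(t)=\lambda\Big(1+\frac t2\Big),\qquad
\Sigma_t=\Sigma(r(t),2\pi-r(t)).$$
Suppose that the solution has been constructed up to $t_j$, and that
$v_j:=v(t_j)\in H^k$ is a gradient in $\Sigma_{t_j}$. Suppose also that the
numbers $\varepsilon_i:=\|v_i\|_3$ satisfy \eqref{fast}.

\smallskip
\noindent\emph{Step 1: definition of the control.}
Write $v_j=\nabla\Psi$ in $\Sigma_{t_j}$, where $\Psi$ has mean zero. Extend
$\Psi$ to $\T^3$ by a reflection operator bounded on $H^1,\dots,H^{k+1}$,
uniformly in $j$. Then $w_j:=v_j-\nabla\Psi$ satisfies
$$\PP w_j=v_j,\qquad w_j=0\text{ in }\Sigma_{t_j},\qquad
\|w_j\|_n\leqslant C\|v_j\|_n\quad(n\leqslant k).$$
Define $f$ on $(t_j,t_{j+1})$ by applying the map of Lemma \ref{Lem:heat} to
each component of $w_j(\cdot,x_3)$, for each $x_3$. This operation commutes
with $\partial_3$. Hence $f$ vanishes in $\Sigma_{t_j}$, is supported in
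$\omega$, and satisfies $\|f\|_{L^2H^n}\leqslant\Lambda_j\|v_j\|_n$.

Since $\Lambda_j\varepsilon_j$ is small, Proposition \ref{Prop:wp}(i) shows
that the solution exists on $[t_j,t_{j+1}]$, with
$\|v\|_\infty\leqslant\lambda/2$ and
\begin{equation}\label{tame}
\|f\|_{L^2(t_j,t_{j+1};H^n)}+\sup_{[t_j,t_{j+1}]}\|v\|_n
\leqslant\Lambda_j\|v_j\|_n,\qquad3\leqslant n\leqslant k.
\end{equation}
A product $\Lambda_1\cdots\Lambda_j$ is again bounded by some $\exp(Cj^C)$. So
\eqref{tame} also gives $\|v\|_k\leqslant\Lambda_j$ on this interval.

\smallskip
\noindent\emph{Step 2: the induction hypotheses at $t_{j+1}$.}
Let $w$ solve \eqref{W} with $w(t_j)=w_j$. By Lemma \ref{Lem:prop},
$w(t_{j+1})=0$ in $\Sigma_{t_{j+1}}$. So $v_{j+1}$ is a gradient there.

Next, the solution of $\partial_tz-\Delta_hz=f$, $z(t_j)=w_j$, vanishes at
$t_{j+1}$. The difference $v-\PP z$ vanishes at $t_j$ and satisfies
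$(\partial_t-\Delta_h)(v-\PP z)=-\PP(v\cdot\nabla v)$. Therefore
$$\varepsilon_{j+1}\leqslant C\sup\|v\|_3\|v\|_4
\leqslant C\sup\|v\|_3^{3/2}\|v\|_5^{1/2}\leqslant\Lambda_j\varepsilon_j^{3/2},$$
and \eqref{fast} propagates.

\smallskip
\noindent\emph{Step 3: conclusion.}
Interpolation gives
$\|v_j\|_{k-1}\leqslant\Lambda_j\varepsilon_j^{1/(k-3)}$. By \eqref{tame} and
\eqref{fast}, $f$ belongs to $L^2(0,T_1;H^{k-1})$, and $\|v(t)\|_{k-1}\to0$ as
$t\to T_1$. \hfill$\Box$

\section{Null controllability for large data}\label{Sec:global}

\subsection{Approximate controllability}

\begin{Prop}\label{Prop:approx}
Let $u_0\in H^k$ be divergence free, and let $T_1,\varepsilon>0$. There are
$\nu\in(0,T_1]$, a drift vanishing near $0$ and $\nu$, and a smooth $f$
supported in $\omega$, such that the solution of \eqref{V} with $v(0)=u_0$
exists on $[0,\nu]$ and satisfies $\|v(\nu)\|_k\leqslant\varepsilon$.
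\end{Prop}

\noindent\textbf{Proof of Proposition \ref{Prop:approx}:}

\noindent\emph{Step 1: a drift whose trajectories all visit $\omega$.}
Consider the group generated by the flows of the elements of $\mathcal A$. By
Proposition \ref{Prop:drift}(i), its orbits are open, so there is only one. Each
point of $\T^3$ thus has a neighbourhood which is carried into $\omega$ by some
drift vanishing near its endpoints. Running this drift backwards returns every
point to its starting position. By compactness and concatenation, we obtain a
drift $a$ on $[0,1]$, vanishing near $0$ and $1$, all of whose trajectories
enter $\omega$.

\smallskip
\noindent\emph{Step 2: the transport problem.}
Choose a finite partition of unity $(\chi_i)$ on $\T^3$ and intervals
$I_i\subset(0,1)$ such that the flow of $a$ carries
$\operatorname{supp}\chi_i$ into $\omega$ at all times of $I_i$. Let
$\alpha_i(t)$ be smooth, equal to $1$ before $I_i$ and to $0$ after $I_i$.
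Given a smooth divergence-free field $u_0'$, let $w_i$ solve
$$\partial_tw_i+L_aw_i=0,\qquad w_i(0)=\chi_iu_0'.$$
Then $f:=\sum\alpha_i'w_i$ is supported in $\omega$. By \eqref{Lie}, the smooth
field $v^1:=\PP\sum\alpha_iw_i$ satisfies
$$\partial_tv^1+\PP L_av^1=\PP f,\qquad v^1(0)=u_0',\qquad v^1(1)=0.$$

\noindent\emph{Step 3: scaling.}
In \eqref{V}, use the drift $\nu^{-1}a(t/\nu)$ and the control
$\nu^{-1}f(t/\nu)$. The remainder $e(t):=v(\nu t)-v^1(t)$ solves
$$\partial_te+\PP L_ae-\nu\Delta_he
=\nu\Delta_hv^1-\nu\PP\big((v^1+e)\cdot\nabla(v^1+e)\big).$$
The $H^k$ energy estimate gives
$$\tfrac d{dt}\|e\|_k\leqslant C_a\|e\|_k+\nu C'(1+\|e\|_k^2),$$
where $C_a$ depends only on $a$ and $k$, and $C'$ is independent of $\nu$.
Choose first $u_0'$ with $e^{C_a}\|u_0-u_0'\|_k\leqslant\varepsilon/2$, and
then $\nu$ small. The remainder exists on $[0,1]$, and
$\|v(\nu)\|_k=\|e(1)\|_k\leqslant\varepsilon$. \hfill$\Box$

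\subsection{Proof of Theorem \ref{Thm:NS}}

Let $T_1=\min\{1,T/5\}$. Let $\varepsilon'$ be the threshold of Proposition
\ref{Prop:slab}, and let $\varepsilon$ correspond to it in Proposition
\ref{Prop:expand}. Starting from $u_0$, apply Propositions \ref{Prop:approx},
\ref{Prop:expand} and \ref{Prop:slab} in this order, and then extend everything
by zero up to time $T$.

We obtain a drift vanishing near $0$ and $T$, a control
$f\in L^2(0,T;H^{k-1})$, and a solution $v\in C([0,T];H^{k-1})$ of \eqref{V}
with $v(T)=0$. Moreover, $v$ is bounded in $H^k$ on the time support of the
drift. The pair $(u,F)$ defined by \eqref{back} therefore has the required
regularity and support, and it satisfies $u(0)=u_0$ and $u(T)=0$.
\hfill$\Box$

\section{Conclusion and open problems}\label{Sec:ccl}

On the torus, removing the vertical viscosity imposes no geometric condition
and no minimal time for null controllability, although it destroys the
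controllability of the linearization at rest.

We have not optimized the regularity of the data. The Cauchy problem is locally
well posed with little more than half a vertical derivative in $L^2$
\cite{CDGG,If}, and we do not know whether Theorem \ref{Thm:NS} holds at that
level. Our force does not tend to zero with $u_0$, because the drift of
Proposition \ref{Prop:expand} is fixed. The optimal cost for small data is
unknown. Domains with walls, and viscosity in a single direction, are not
covered by our proof.

\appendix

\section{Construction of the drifts}\label{App:drift}

In both appendices, $\psi$ is a Morse function on $\T^2$ whose critical points
lie in $\omega_0$. One obtains it by composing $\cos x_1+\cos x_2$ with a
suitable diffeomorphism.

\medskip
\noindent\textbf{Proof of Proposition \ref{Prop:drift}:}
For a vector distribution $\mu$, the field $\PP\mu$ is harmonic outside
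$\operatorname{supp}\mu$. If $\mu$ annihilates $\PP b$ for all
$b\in C_c^\infty(\omega')$, where $\omega'$ is open, then $\PP\mu=0$ in
$\omega'$. By analyticity, $\PP\mu$ vanishes on every component of
$\T^3\setminus\operatorname{supp}\mu$ which meets $\omega'$.

\smallskip
\noindent\emph{Step 1: proof of (i).}
Suppose that $e\cdot a(x)=0$ for all $a\in\mathcal A$. Then $\PP(e\delta_x)$ is
supported at $x$. Up to a phase and a constant factor, its Fourier
coefficients are $e-q(q\cdot e)/|q|^2$ for $q\neq0$, and they must be polynomial
in $q$. Being bounded, they are constant. This forces $e=0$.

\smallskip
\noindent\emph{Step 2: distributions carried by two planes.}
Let $c_+\neq c_-$ in $\T$, let $\mu_\pm\in\mathcal D'(\T^2)$, and set
$$\mu=(\mu_-\otimes\delta_{c_-}+\mu_+\otimes\delta_{c_+})\,e_3.$$
Assume that $\PP\mu$ vanishes outside the two planes. For $\xi\neq0$, the
horizontal Fourier coefficient of $(\PP\mu)_3$ is
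$$|\xi|^2(|\xi|^2-\partial_3^2)^{-1}
\big(\widehat\mu_-(\xi)\delta_{c_-}+\widehat\mu_+(\xi)\delta_{c_+}\big).$$
This is a continuous function of $x_3$, so it vanishes identically, and
$\widehat\mu_\pm(\xi)=0$. For $\xi=0$, the coefficient is the constant
$(\widehat\mu_-(0)+\widehat\mu_+(0))/2\pi$. Hence $\mu_-$ and $\mu_+$ are
opposite constants.

\smallskip
\noindent\emph{Step 3: proof of (ii).}
Suppose that a distribution $\mu$ of this form annihilates $\mathcal A$. Since
$|c_-|<2\lambda$, both layers bounded by the two planes meet $\omega$. So
Step 2 applies. Testing against the fields $\beta$ gives $\mu_-=0$ in
$\omega_h$, and thus $\mu=0$. By the Hahn--Banach theorem, the pairs of traces
of $a_3$, for $a\in\mathcal A$, are dense in $C^\infty(\T^2)^2$. It suffices to
approximate $(-2,2)$.

\smallskip
\noindent\emph{Step 4: proof of (iii).}
Take $\omega'=\omega_h\times(\lambda,2\lambda)$, $c_-=0$ and $\mu_+=0$. The
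complement of a single plane is connected. So Step 2 shows in the same way that
the traces $(\PP b)_3|_{x_3=0}$, for $b\in C_c^\infty(\omega')$, are dense in
$C^\infty(\T^2)$. Choose $a^0=\PP b$ whose trace is close to $\psi$ in $C^2$,
and then choose $\delta$ and $c_0$ small. \hfill$\Box$

\section{Proof of the Carleman estimate}\label{App:Carl}

\noindent\textbf{Proof of Proposition \ref{Prop:Carl}:}
Here norms, scalar products and integrals are taken over
$(0,\tau)\times\T^3$. Let $\varphi=e^{\gamma\psi}$, and let $C_0$ bound the
operator norm of the Hessian $\psi''$. We fix $\gamma>0$ such that
$$4\gamma|\nabla\psi|^2\geqslant8C_0+2\quad\text{outside }\omega_0.$$
We have $e^\Phi Pv=(S+A+Y)z-\frac12(\partial_3U_3)z$, where
$$S=-\Delta_h-s^2|\nabla\varphi|^2-sR\theta',\qquad
A=\partial_t+2s\nabla\varphi\cdot\nabla_h+s\Delta\varphi,$$
$$Y=U_3\partial_3+\tfrac12\partial_3U_3.$$
The operator $S$ is symmetric, while $A$ and $Y$ are skew-symmetric.
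Integration by parts gives
\begin{align*}
2\re\langle Sz,Az\rangle&=\int4s\,\varphi''(\nabla_hz,\nabla_h\bar z)
+\big(4s^3\varphi''(\nabla\varphi,\nabla\varphi)-s\Delta^2\varphi
+sR^2\theta''\big)|z|^2,\\
2\re\langle Sz,Yz\rangle&=2\re\big\langle\nabla_hz,\;
G\,\partial_3z+\tfrac12(\partial_3G)z\big\rangle,\\
\re\langle Sz,\varphi z\rangle&=\int\varphi|\nabla_hz|^2
-\big(s^2\varphi|\nabla\varphi|^2+sR\theta'\varphi
+\tfrac12\Delta\varphi\big)|z|^2.
\end{align*}
Since $\Phi$ is independent of $x_3$, we have
$\|\partial_3z\|\leqslant3N\|z\|$. So the second line is bounded by
$CRN\|\nabla_hz\|\|z\|$.

Put $\Gamma=(4C_0+1)\gamma$. Then
$\|Sz\|^2\geqslant\Gamma s\re\langle Sz,\varphi z\rangle-Cs^2\|z\|^2$. Moreover,
$$\varphi''\geqslant\gamma^2\varphi\,\nabla\psi\otimes\nabla\psi
-C_0\gamma\varphi\,\mathrm{Id}.$$
Combining these relations, we find
\begin{align*}
\|(S+A+Y)z\|^2&\geqslant\|Sz\|^2+2\re\langle Sz,(A+Y)z\rangle\\
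&\geqslant\int s\gamma\varphi|\nabla_hz|^2
+s^3\gamma^3\varphi^3|\nabla\psi|^2\big(4\gamma|\nabla\psi|^2-8C_0-1\big)|z|^2\\
&\qquad-C(s^2+sR^2)\|z\|^2-CRN\|\nabla_hz\|\|z\|.
\end{align*}
The coefficient of $s^3|z|^2$ is bounded on $\omega_0$, and it is bounded below
by a positive constant outside $\omega_0$. Hence
\begin{align*}
s^3\|z\|^2+s\|\nabla_hz\|^2&\leqslant C\|e^\Phi Pv\|^2
+Cs^3\|z\|^2_{L^2(\mathcal T)}\\
&\qquad+C(s^2+sR^2)\|z\|^2+CRN\|\nabla_hz\|\|z\|.
\end{align*}
By \eqref{sN}, the last two terms are at most
$R^Cs^{-1/4}(s^3\|z\|^2+s\|\nabla_hz\|^2)$. They are absorbed by the left-hand
side when $m_0$ is large. \hfill$\Box$

\end{document}
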